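\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

\title[The Signorini Problem with Coulomb Friction]{The Variable Coefficient Signorini Problem with Coulomb Friction: Uniqueness and Non-Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the question whether a small friction coefficient forces uniqueness in the Signorini problem of linear elasticity with Coulomb friction. The answer depends on the dimension. In the plane, for arbitrary smooth anisotropic coefficients, there is a threshold, independent of the load, below which weak solutions are unique and depend Lipschitz continuously on the load. In three dimensions there is \emph{no} threshold: for every smooth isotropic body and every friction coefficient which does not vanish identically, we construct a smooth load with two distinct solutions, both smooth up to the contact surface.\\
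The planar result rests on an energy inequality with a holomorphic weight that is built from the two solutions under comparison. The three-dimensional result rests on an open pointwise condition which allows one to split a free elastic field into two frictional equilibria, and on oscillations transversal to the slip direction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article deals with the uniqueness of solutions to the \emph{Signorini problem with Coulomb friction}. An elastic body $\Omega\subset\R^d$, $d\in\{2,3\}$, is clamped on a part $\Gamma_D$ of its boundary, is free on a part $\Gamma_N$, and rests on a rigid obstacle along a part $\Gamma_C$. Let $\sigma(u)=\mathbf{C}(x)\nabla u$ be the stress and $\nu$ the \emph{inner} unit normal. On $\p\Omega$ we split the displacement and the traction into their tangential and normal parts,
\[
u=u_T+u_\nu\nu,\qquad t:=-\sigma(u)\nu=\tau+p\nu .
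\]
Given a load $f$ and a friction coefficient $\F\geq 0$, the problem reads
\begin{equation}\label{eq:SC}
\begin{aligned}
-\dive\sigma(u)=f&\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma_D,\qquad t=0\ \text{ on }\Gamma_N,\\
u_\nu\geq0,\quad p\geq 0,\quad p\,u_\nu=0&\ \text{ on }\Gamma_C,\\
|\tau|\leq \F p,\quad \tau\cdot u_T=-\F p|u_T|&\ \text{ on }\Gamma_C .
\end{aligned}
\end{equation}
The second line is the thin obstacle condition. The third line is Coulomb's law. It divides the contact set further into a \emph{stick zone}, where $u_T=0$, and a \emph{slip zone}, where $u_T\neq0$.

For $\F=0$ the solution is the unique minimizer of a convex functional. The same holds for the scalar model of \eqref{eq:SC}, the variable coefficient thin obstacle problem, whose regular free boundary was shown by Koch, R\"uland and Shi \cite{KRS} to be smooth or analytic together with the coefficients. For $\F\neq 0$ there is no such functional, and already the step which precedes any regularity theory is missing. Existence for small $\F$ has been known since \cite{NJH80}. Whether the solution is then unique has remained one of the basic open questions of contact mechanics, see \cite{EJK05}, \cite{Re06}. Since \eqref{eq:SC} is positively homogeneous in $(u,f)$, the size of the load plays no role. The question is whether a given body has a threshold for $\F$ below which every load produces at most one solution.

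\subsection{Main results and ideas}

Our first result gives such a threshold in the plane. The standing assumptions (A1), (A2) and the notion of a weak solution are stated in Section \ref{sec:conv}.

\begin{thm}\label{thm:2d}
Let $d=2$ and assume (A1), (A2). Let $\eta\in C^\infty(\p\Omega)$ with $0\leq\eta\leq1$ and $\supp\eta\subset\Gamma_C$. There are constants $F_0,C>0$, depending only on $\Omega$, the partition of $\p\Omega$, $\mathbf{C}$ and $\eta$, with the following property. If $\F=F\eta$ with $0\leq F\leq F_0$, and if $u^1,u^2$ are weak solutions of \eqref{eq:SC} with loads $f^1,f^2\in L^2(\Omega)$, then
\[
\|u^1-u^2\|_{L^2(\Omega)}\leq C\|f^1-f^2\|_{L^2(\Omega)} .
\]
In particular, every load admits at most one weak solution.
\end{thm}

No assumption is made on the contact set, on the stick and slip zones, or on the regularity of the solutions. The support condition on $\F$ is the one used in the existence theory \cite{Ja83}, \cite{EJ98}. It permits $\eta=1$ on $\Gamma_C$ if $\Gamma_C$ is a whole component of $\p\Omega$.

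In three dimensions the corresponding statement fails in every isotropic body.

\begin{thm}\label{thm:3d}
Let $d=3$, assume (A1), (A2), and let $\mathbf{C}$ be isotropic, with possibly variable Lam\'e coefficients. Let $\F\in C^\infty(\overline{\Gamma}_C)$ be non-negative and not identically zero. Then there is a load $f\in C^\infty(\overline\Omega)$ for which \eqref{eq:SC} has two distinct solutions
\[
u^1,u^2\in H^1(\Omega)\cap C^\infty(\overline\Omega\setminus\Gamma_D).
\]
\end{thm}

Thus neither the smallness of $\F$ nor the smoothness of the solutions restores uniqueness. Theorem \ref{thm:3d} also applies to the \emph{quasistatic} problem, in which $u_T$ is replaced by the sliding velocity in Coulomb's law. Indeed, with $s\geq0$ denoting time, $su^1$ and $su^2$ are two evolutions starting from rest under the proportional loading $sf$.

We point out what is not claimed. The constant $F_0$ is not explicit. The load in Theorem \ref{thm:3d} depends on $\F$, and we do not decide what happens for a fixed load as $\F\to0$. We also do not address existence for large $\F$.

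Let us describe the main ideas.

\medskip
\emph{The difference of two solutions.} Let $w=u^2-u^1$ have the traction $\tau+q\nu$. Wherever the contact laws hold pointwise, they imply
\begin{equation}\label{eq:diff}
q\,w_\nu\leq 0,\qquad \tau\cdot w_T\leq \F|q||w_T| .
\end{equation}
Indeed, $\tau\cdot w_T\leq-\F q(|u^2_T|-|u^1_T|)$. The energy of $w$ is therefore at most $\int\F|q||w_T|$. This integral is not bounded by a multiple of the energy, since $|q|$ is not controlled in $H^{-1/2}$. For this reason the smallness of $\F$ cannot be used in a direct way.

\medskip
\emph{A holomorphic weight.} If $d=2$, the traction is to leading order the real part of a holomorphic vector multiplied by a Hermitian matrix. By \eqref{eq:diff} it has a sign when paired with a certain discontinuous function of $w$. We multiply this function by a complex factor close to one, chosen such that the remaining jump points in the normal direction and has the sign required by Kato's inequality. The argument of this factor is absorbed into a holomorphic weight $X$. The weight may be unbounded, but it tends to one in $L^4$ as $\F\to0$. The resulting weighted energy inequality (Proposition \ref{prop:weighted}) is sufficient for a compactness argument.

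\medskip
\emph{Splitting a free field.} If $d=3$, we prescribe the difference $w$ first and recover $u^1$, $u^2$ and $f$ afterwards. The inequalities \eqref{eq:diff} do not tell us how to do this continuously, because the two solutions have to exchange the roles of sticking and slipping. We show that a smooth splitting exists under the open condition
\[
\tau\cdot e+\F\sgn(\tau\cdot n)\,q<0,\qquad e=w_T/|w_T|,\quad n\perp e
\]
(Proposition \ref{prop:split}).

\medskip
\emph{Transversal oscillations.} A fast oscillation of $w_T$ in the direction $n$ changes $\tau\cdot n$ and $q$, but to leading order neither $w$ nor $\tau\cdot e$. For a profile with two harmonics it makes the mean of $\sgn(\tau\cdot n)q$ as negative as we wish. This compensates for any smallness of $\F$ (Proposition \ref{prop:osc}). In the plane the direction $n$ does not exist.

\subsection{Literature and related results}
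The formulation \eqref{eq:SC} goes back to Duvaut and Lions \cite{DL76}. Existence for small $\F$ is due to Ne\v{c}as, Jaru\v{s}ek and Haslinger \cite{NJH80}, Jaru\v{s}ek \cite{Ja83}, and Eck and Jaru\v{s}ek \cite{EJ98}. Our Lemma \ref{lem:reg} is a variant of their regularity estimate. In the plane, Ballard and Iurlano \cite{BI} obtained existence beyond the small friction regime, using the structure of the two-dimensional boundary operator which we exploit as well.

Much less was known about uniqueness. For finite element discretizations it holds below a threshold which degenerates with the mesh size \cite{Ha83}. Hild \cite{Hi03}, \cite{Hi04} constructed multiple solutions in the plane for large $\F$. Renard \cite{Re06} proved a conditional result: a solution is the only one if $\F$ is small compared with a multiplier norm of its own slip direction field. Ballard and Jaru\v{s}ek \cite{BJ11} analyzed a model problem for a flat punch on a half-plane. For the quasistatic problem, Ballard \cite{Ba99} gave an example of non-uniqueness with small friction and finitely many degrees of freedom. To our knowledge, Theorem \ref{thm:2d} is the first unconditional uniqueness theorem for \eqref{eq:SC} in general planar bodies, and Theorem \ref{thm:3d} gives the first example of non-uniqueness for \eqref{eq:SC} in a fixed body with arbitrarily small friction.

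Absorbing a boundary argument into a holomorphic factor is the classical device for scalar Riemann-Hilbert problems \cite{Mu53}. The use of a fast one-dimensional oscillation to reach an open pointwise condition is borrowed from convex integration \cite{Gr86}.

\subsection{Outline of the article}
Section \ref{sec:prelim} fixes the setting and recalls the boundary operators. In Section \ref{sec:2d} we derive the weighted energy inequality and prove Theorem \ref{thm:2d}. Section \ref{sec:3d}, which is independent of Section \ref{sec:2d}, contains the construction for Theorem \ref{thm:3d}. The Appendix, Section \ref{sec:app}, provides the proofs of two auxiliary lemmas.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and normalizations}\label{sec:conv}
We work under the following assumptions.
\begin{itemize}
\item[(A1)] $\Omega$ is a bounded connected domain with $C^\infty$ boundary, and $\p\Omega$ is the disjoint union of $\Gamma_D,\Gamma_N,\Gamma_C$. The set $\Gamma_D$ is closed and has non-empty interior. The set $\Gamma_C$ is open, non-empty and contained in one component $\Gamma$ of $\p\Omega$, and $\overline\Gamma_C\cap\Gamma_D=\emptyset$.
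\item[(A2)] $\mathbf{C}\in C^\infty(\overline\Omega)$ has the usual major and minor symmetries and is positive definite on symmetric matrices.
\end{itemize}
Let $V:=\{v\in H^1(\Omega;\R^d)|\ v=0\text{ on }\Gamma_D\}$ and $a(u,v):=\int_\Omega\sigma(u):\nabla v$. If $-\dive\sigma(u)=f\in L^2(\Omega)$, the traction $t\in H^{-1/2}(\p\Omega)$ is defined by $\langle t,v\rangle=a(u,v)-\int_\Omega f\cdot v$. For $\F$ with compact support in $\Gamma_C$, such a field $u$ is a \emph{weak solution} of \eqref{eq:SC} if it belongs to $\mathcal{K}:=\{v\in V|\ v_\nu\geq0\text{ on }\Gamma_C\}$ and
\begin{equation}\label{eq:weak}
\langle t,v-u\rangle+\langle \F p,|v_T|-|u_T|\rangle\geq0\qquad\text{for all }v\in\mathcal{K}.
\end{equation}
The solutions in Theorem \ref{thm:3d} satisfy the conditions on $\Gamma_C$ pointwise, and hence also satisfy \eqref{eq:weak}.

A smooth initial gap, or a smooth slip inherited from a previous time step, replaces $u$ by $u+g$ in the contact laws. This reduces to \eqref{eq:SC}: one extends $g$ to a smooth field in $V$ with zero traction and changes $f$ accordingly.

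\subsection{Notation}
\begin{itemize}
\item $\Lambda:=(-\Delta)^{1/2}$, on the circle or on $\R^2$, and $\|\cdot\|_s$ is the $H^s$ norm on the boundary.
\item The product $\xi\cdot\xi'$ is bilinear, also for complex vectors.
\item $D$ is the unit disc, and $\p,\bar\p$ are the Wirtinger derivatives.
\item $B_r\subset\R^2$ is the disc of radius $r$ around the origin, $(r,\theta)$ are polar coordinates with frame $e_r,e_\theta$, and $\cA:=\{1/2\leq|x|\leq3\}$.
\item For $2\pi$-periodic functions of a variable $s$, the mean is $\langle\cdot\rangle$, and $|\p_s|e^{iks}:=|k|e^{iks}$.
\end{itemize}

\subsection{Boundary operators}\label{sec:ops}
Let $L$ be the Dirichlet-to-Neumann map, which sends the boundary values of a solution of $\dive\sigma(v)=0$ to its traction. We use the following classical facts, see for instance \cite{NU95}, \cite{Han14}. The map $L$ is a classical pseudodifferential operator of order one on $\p\Omega$, and $\langle Lv,v\rangle=a(v,v)\geq0$. Its principal symbol is Hermitian and positive definite. It is the symbol of the corresponding operator for the tangent half-space with frozen coefficients. By $H^2$ regularity for the Dirichlet problem, a solution of $-\dive\sigma(u)=f$ satisfies
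\begin{equation}\label{eq:b}
t=Lu+b,\qquad \|b\|_{1/2}\leq C\|f\|_{L^2(\Omega)} .
\end{equation}

For the isotropic half-space $\{x_3>0\}$ with Lam\'e constants $\lambda,\mu$, the operator $L_0w=\tau+q\nu$ is given by
\begin{equation}\label{eq:flat}
\tau=\Lambda\big(c\,\Pi+\mu(1-\Pi)\big)w_T-\kappa\nabla w_\nu,\qquad q=c\,\Lambda w_\nu+\kappa\dive w_T .
\end{equation}
Here $\Pi$ is the orthogonal projection onto gradients in $\R^2$, and
\[
c=\frac{2\mu(\lambda+2\mu)}{\lambda+3\mu}>\kappa=\frac{2\mu^2}{\lambda+3\mu}>0 .
\]
One obtains \eqref{eq:flat} by evaluating the tractions of the decaying solutions $\nabla H$, $e_3\times\nabla H$ and $x_3\nabla H-\frac{\lambda+3\mu}{\lambda+\mu}He_3$, where $H=e^{i\xi\cdot x'-|\xi|x_3}$. We write $\cN_0:=L_0^{-1}$. Its kernel is homogeneous of degree $-1$, and its normal-normal entry is $c(c^2-\kappa^2)^{-1}\Lambda^{-1}$.

For $t\in C_c^\infty(\Gamma_C;\R^3)$ let $w\in V$ solve $a(w,v)=\int t\cdot v$ for all $v\in V$, and put $\cN t:=w|_{\p\Omega}$. By elliptic regularity $w\in C^\infty(\overline\Omega\setminus\Gamma_D)$, and on $\Gamma_C$ the operator $\cN$ is a parametrix of $L$. Near a point $x_0\in\Gamma_C$ we choose coordinates on $\p\Omega$ and an orthonormal frame $(E_1,E_2,\nu)$ with $E_j=\p_j$ at $x_0$. We express all fields in this frame and set
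\[
\cN^\delta t(x):=\delta^{-1}\big(\cN[t(\cdot/\delta)]\big)(\delta x).
\]
We postpone the proof of the following lemma to the Appendix.

\begin{lem}\label{lem:scale}
Let $\cN_0$ be formed with the Lam\'e constants at $x_0$. For $\chi\in C_c^\infty(\R^2)$ and $s\in\R$ we have $\chi\cN^\delta\chi\to\chi\cN_0\chi$ in the operator norm from $H^s$ to $H^{s+1}$ as $\delta\to0$.
\end{lem}

\section{Uniqueness in Two Dimensions}\label{sec:2d}

In this section $d=2$. After scaling, $\Gamma$ has length $2\pi$, and we identify it with $\p D$ by arc length. Vector fields on $\Gamma$ are written as $y=(y_1,y_2)$ in the frame formed by the unit tangent and $\nu$. We first record the regularity which is needed to use \eqref{eq:diff}. We then derive the weighted energy inequality and conclude by compactness.

\subsection{Regularity and the holomorphic weight}

\begin{lem}\label{lem:reg}
There is $F_1>0$ such that the following holds for $\F=F\eta$ with $F\leq F_1$. Every weak solution with $f\in L^2(\Omega)$ satisfies $u\in H^1_{loc}(\Gamma_C)$ and $t\in L^2_{loc}(\Gamma_C)$, and the contact laws in \eqref{eq:SC} hold almost everywhere on $\Gamma_C$.
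\end{lem}

The proof is given in the Appendix. For a real function or vector $y\in H^1(\Gamma)$ with harmonic extension $U$ to $D$ we put
\[
\Psi[y]:=\Lambda y-iy' .
\]
This is the boundary value of the holomorphic function $2z\,\p U$. We note that $U\in W^{1,4}(D)$.

Let $Z$ be the principal symbol of $L$ on $\Gamma$ at the frequency $+1$. As $L$ is real, the symbol at the frequency $-1$ is $\overline Z$. Hence, on $\Gamma$, the operator $L$ agrees with $y\mapsto\Ree(Z\Psi[y])$ up to an operator of order zero. We extend $Z$ to a smooth, positive definite Hermitian matrix on $\overline D$.

\begin{lem}\label{lem:weight}
Let $\vartheta\in L^\infty(\Gamma)$ be real with $\|\vartheta\|_\infty\leq1/8$. Let $X$ be the zero-free holomorphic function in $D$ with $|X(0)|=1$ whose argument is the harmonic extension of $\vartheta$.
\begin{itemize}
\item[(i)] $X$ and $1/X$ are bounded in the Hardy space $\mathcal{H}^8$ by an absolute constant.
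\item[(ii)] If $\|\vartheta\|_\infty\to0$, then $X\to1$ locally uniformly, in $L^4(D)$ and in $L^4(\Gamma)$.
\item[(iii)] If $y\in H^1(\Gamma)$ has the harmonic extension $U$, then for all $v\in W^{1,4}(D)$
\begin{equation}\label{eq:green}
\int_\Gamma vX\Psi[y]=4\int_D X\,\bar\p v\,\p U .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
We have $|X|^{\pm8}\cos1\leq\Ree X^{\pm8}$, so (i) follows from the mean value property. In (ii), $\log X\to0$ in $\mathcal{H}^2$, and the claim follows from this and (i). For (iii) we apply the Cauchy-Green formula on discs of radius $r<1$ and let $r\to1$. This is justified because $X\p U\in\mathcal{H}^{4/3}$ and $v$ is continuous on $\overline D$.
\end{proof}

\subsection{The weighted energy inequality}

\begin{prop}\label{prop:weighted}
There are $F_2,C>0$, depending only on $Z$, with the following property. Let $0\leq F\leq F_2$, and let $y\in H^1(\Gamma;\R^2)$ and $t\in L^2(\Gamma;\R^2)$ satisfy
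\begin{equation}\label{eq:diff2}
y_2t_2\leq0,\qquad y_1t_1\leq F|t_2||y_1|\qquad\text{almost everywhere.}
\end{equation}
Let $U$ be the harmonic extension of $y$ and $g:=t-\Ree(Z\Psi[y])$. Then there is a weight $X$ as in Lemma \ref{lem:weight}, with $\|\vartheta\|_\infty\leq CF$, such that
\begin{equation}\label{eq:weighted}
\begin{split}
4\Ree\int_DX\,\bar\p(Z^TU)\cdot\p U&+\int_\Gamma|X|\,y\cdot g\\
&\leq CF\Big(\int_D|X|(|\nabla U|^2+|U|^2)+\int_\Gamma|X||y||g|\Big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: The test vector.} Define $\varsigma:\Gamma\to\{\pm1\}$ by $\varsigma=\sgn y_2$ where $y_2\neq0$. Where $y_2=0$, choose $\varsigma$ measurably such that $\varsigma t_2\leq0$. By \eqref{eq:diff2} we have $\varsigma y_2=|y_2|$ and $\varsigma t_2=-|t_2|$ almost everywhere. Consequently
\begin{equation}\label{eq:sign}
\varphi\cdot t\leq0,\qquad\text{where }\varphi:=(y_1,\ y_2+F\varsigma|y_1|).
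\end{equation}

\emph{Step 2: Straightening the jump.} Put $\gamma:=Z_{21}/Z_{11}$ and $m:=\det Z/Z_{11}$. The function $m$ is real and positive, and
\begin{equation}\label{eq:m}
(e_2-\gamma e_1)\cdot Z\xi=m\,\xi_2\qquad\text{for all }\xi\in\mathbb{C}^2 .
\end{equation}
Fix a smooth, $0$-homogeneous function $\chi:\R^2\setminus\{0\}\to[0,1]$ with $\chi(y)=1$ for $|y_2|\leq|y_1|/2$ and $\chi(y)=0$ for $|y_2|\geq|y_1|$. Set $\chi(0):=0$ and
\[
\omega:=1-F\gamma\,\varsigma\sgn(y_1)\chi(y).
\]
Using $\varsigma^2=1$ and $\varsigma y_2=|y_2|$ we compute
\begin{equation}\label{eq:jump}
\omega\varphi=y+F\gamma\,\ell(y)+F\varsigma|y_1|(e_2-\gamma e_1),
\end{equation}
where
\[
\ell(y):=(1-\chi)\sgn(y_2)|y_1|\,e_1-\chi\sgn(y_1)|y_2|\,e_2-F\chi y_1e_2 .
\]
The functions $(1-\chi)\sgn y_2$ and $\chi\sgn y_1$ are smooth and $0$-homogeneous away from the origin. Hence $\ell$ is Lipschitz on $\R^2$, uniformly for $F\leq1$, and $\ell(0)=0$.

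Let $X$ be the weight associated with $\vartheta:=-\arg\omega$. Then $\|\vartheta\|_\infty\leq CF$, and $X\omega=|X||\omega|$ on $\Gamma$. We multiply \eqref{eq:sign} by this positive function and use \eqref{eq:m} and \eqref{eq:jump}. This gives
\begin{equation}\label{eq:three}
\begin{split}
0\geq{}&\Ree\int_\Gamma X\,(y+F\gamma\ell(y))\cdot Z\Psi[y]\\
&+F\int_\Gamma m|y_1|\Ree\big(X\varsigma\Psi[y_2]\big)+\int_\Gamma|X||\omega|\,\varphi\cdot g .
\end{split}
\end{equation}
For the first term we apply \eqref{eq:green} componentwise with $v=Z^T(U+F\gamma\ell(U))$. In the last term we use $|\omega|\varphi=y+O(F|y|)$. These two terms thus equal the left hand side of \eqref{eq:weighted}, up to errors which are bounded by its right hand side.

\emph{Step 3: The jump term.} It remains to bound the middle term in \eqref{eq:three} from below. The operator $R_h:=(1+h\Lambda)^{-1}$ is an average of Poisson integrals, and hence is the convolution with a probability measure. Therefore $(1-R_h)|y_2|\leq\varsigma(1-R_h)y_2$. Dividing by $h$ and letting $h\to0$ in $L^2$ yields Kato's inequality $\Lambda|y_2|\leq\varsigma\Lambda y_2$. Moreover $|y_2|'=\varsigma y_2'$ almost everywhere. Thus $\varsigma\Psi[y_2]-\Psi[|y_2|]$ is real and non-negative.

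Let $W$ be the harmonic extension of $|y_2|$. Since $\Ree X\geq|X|/2$, the middle term is at least
\[
F\Ree\int_\Gamma m|y_1|X\Psi[|y_2|]=4F\Ree\int_DX\,\bar\p(m|U_1|)\,\p W .
\]
To estimate $W$, we note that $W$ and $|U_2|$ have the same boundary values. Hence \eqref{eq:green} gives
\[
\int_DX|\p W|^2=\int_DX\,\bar\p|U_2|\,\p W .
\]
Taking real parts and using the Cauchy-Schwarz inequality, we obtain
\[
\int_D|X||\nabla W|^2\leq C\int_D|X||\nabla U_2|^2 .
\]
The middle term is therefore at least $-CF\int_D|X|(|\nabla U|^2+|U|^2)$, which proves \eqref{eq:weighted}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2d}}

\emph{Step 1: Localization.} Choose $\zeta_1,\zeta_2\in C^\infty(\p\Omega;[0,1])$ with $\zeta_1^2+\zeta_2^2=1$, $\supp\zeta_1\subset\Gamma_C$, and $\zeta_2=0$ near $\supp\eta$. Let $F\leq\min\{F_1,F_2\}$, and let $w$ be the trace of $u^2-u^1$. By \eqref{eq:b} the difference of the tractions is $Lw+b$ with $\|b\|_{1/2}\leq C\|f^2-f^1\|_{L^2}$.

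By Lemma \ref{lem:reg} and \eqref{eq:diff}, the pair $y:=\zeta_1w$, $t:=\zeta_1(Lw+b)$ satisfies the assumptions of Proposition \ref{prop:weighted}. Here
\[
g=Kw+\zeta_1b,\qquad Kw:=\zeta_1Lw-\Ree(Z\Psi[\zeta_1w]).
\]
The operator $K$ has order zero and is thus bounded on $L^4$.

Next we test \eqref{eq:weak} for $u^1$ and $u^2$ with fields whose traces are $u^1+\zeta_2^2w$ and $u^2-\zeta_2^2w$, respectively. Both belong to $\mathcal K$, and the friction terms vanish. Adding the two inequalities gives
\begin{equation}\label{eq:outer}
\langle L\zeta_2w,\zeta_2w\rangle+\langle[\zeta_2,L]w+\zeta_2b,\zeta_2w\rangle\leq0 .
\end{equation}

\emph{Step 2: Compactness.} We claim that
\begin{equation}\label{eq:claim}
\|w\|_{L^4(\p\Omega)}\leq C\|b\|_{1/2}\qquad\text{if $F$ is sufficiently small.}
\end{equation}
If not, there are $F_k\to0$ and corresponding $w_k\neq0$, $b_k$ with $\|b_k\|_{1/2}\leq\frac1k\|w_k\|_{L^4}$. Let $y_k,U_k,g_k,X_k$ be as in Step 1 and in Proposition \ref{prop:weighted}. We normalize such that
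\begin{equation}\label{eq:norm}
\int_D|X_k||\nabla U_k|^2+\|\zeta_2w_k\|_{1/2}^2+\|w_k\|_{L^4(\p\Omega)}^2=1 .
\end{equation}
Then $b_k\to0$ in $H^{1/2}$, and hence in $L^4$. Since $|X_k|^{-7}$ is bounded in $L^1(D)$, H\"older's inequality shows that $U_k$ is bounded in $W^{1,7/4}(D)$. This space embeds compactly into $L^6(D)$ and, through the trace, into $L^4(\Gamma)$. After passing to a subsequence we thus have
\begin{itemize}
\item $w_k\to w$ in $L^4(\p\Omega)$ and $\zeta_2w_k\rightharpoonup\zeta_2w$ in $H^{1/2}$,
\item $U_k\to U$ weakly in $W^{1,7/4}(D)$, strongly in $L^6(D)$, and locally smoothly, where $U$ is the harmonic extension of $\zeta_1w$.
\end{itemize}
By Lemma \ref{lem:weight} (ii) and Fatou's lemma, $\nabla U\in L^2(D)$. Hence $w\in H^{1/2}(\p\Omega)$.

The right hand side of \eqref{eq:weighted} tends to zero along the sequence. We add \eqref{eq:weighted} and \eqref{eq:outer} and write the result as $I_k+J_k\leq o(1)$, where
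\begin{align*}
I_k&:=4\int_D(\Ree X_k)\,\overline{\p U_k}\cdot Z\,\p U_k+\langle L\zeta_2w_k,\zeta_2w_k\rangle,\\
J_k&:=4\Ree\int_DX_k\,\big((\bar\p Z^T)U_k\big)\cdot\p U_k+\int_\Gamma|X_k|\,y_k\cdot g_k+\langle[\zeta_2,L]w_k+\zeta_2b_k,\zeta_2w_k\rangle .
\end{align*}
We have used that $\overline{\p U_k}\cdot Z\,\p U_k$ is real. It is also at least a fixed positive multiple of $|\nabla U_k|^2$.

Let $I$ and $J$ be the same expressions with $w_k,X_k,b_k$ replaced by $w,1,0$. Both terms of $I_k$ are non-negative and lower semicontinuous, so $I\leq\liminf I_k$. Since $X_kU_k\to U$ in $L^{7/3}(D)$ and $g_k\to Kw$ in $L^4(\Gamma)$, we have $J_k\to J$. By \eqref{eq:green} with $X=1$ and by density,
\[
I+J=\langle Lw,\zeta_1^2w\rangle+\langle Lw,\zeta_2^2w\rangle=\langle Lw,w\rangle .
\]
Thus $\langle Lw,w\rangle\leq0$, and $w$ is the trace of an infinitesimal rigid motion. As $w=0$ on $\Gamma_D$, we obtain $w=0$.

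It follows that $J_k\to0$, and therefore $I_k\to0$. Together with G\aa rding's inequality for $L$, this shows that all three terms in \eqref{eq:norm} tend to zero. This contradiction proves \eqref{eq:claim}.

\emph{Step 3: Conclusion.} By duality with the $H^2$ estimate for the Dirichlet problem,
\[
\|u^2-u^1\|_{L^2(\Omega)}\leq C\big(\|w\|_{L^2(\p\Omega)}+\|f^2-f^1\|_{L^2(\Omega)}\big).
\]
The theorem now follows from \eqref{eq:claim}. \qed

\section{Non-Uniqueness in Three Dimensions}\label{sec:3d}

In this section $d=3$. We fix $x_0\in\Gamma_C$ with $F:=\F(x_0)>0$ and use the rescaled coordinates of Section \ref{sec:ops}. The scale $\delta$ is chosen last. We first identify conditions under which a free elastic field is the difference of two solutions. We then construct such a field in the half-space, up to small errors, and finally transfer it to the body.

\subsection{Admissible differences}

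We introduce the upper semicontinuous function
\[
\Theta(\alpha,q):=\begin{cases}\sgn(\alpha)\,q&\text{if }\alpha\neq0,\\ |q|&\text{if }\alpha=0.\end{cases}
\]

\begin{defi}\label{def:adm}
Let $R\geq5$. Assume that the coordinate disc $\overline B_{R+2}$ lies in $\Gamma_C$ and that $\F>0$ on it. Let $t=\tau+q\nu$ be smooth and supported in $\overline B_{R+1}$. We call $w=\cN t$ an \emph{admissible difference} if the following conditions hold.
\begin{itemize}
\item[(D1)] $w_\nu=0$ on $B_R$ and $w_\nu\geq0$ on $B_{R+2}$.
\item[(D2)] $|\tau|<\F q$ on $\overline B_{1/2}$. Outside $B_3$ we have $|\tau|\leq-\F q$, with strict inequality on $\p B_3$.
\item[(D3)] $w_T\neq0$ on $\cA$. With $e:=w_T/|w_T|$ and a smooth unit tangent field $n\perp e$,
\begin{equation}\label{eq:star}
\tau\cdot e+\F\,\Theta(\tau\cdot n,q)<0\quad\text{on }\cA .
\end{equation}
Moreover, $\tau\cdot n<0$ on $\p B_{1/2}$ and $\tau\cdot n>0$ on $\p B_3$.
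\end{itemize}
\end{defi}

Since $\Theta$ is upper semicontinuous, \eqref{eq:star} is an open condition on the values of $(e,n,\tau,q,\F)$.

\begin{prop}[Splitting]\label{prop:split}
If $w$ is an admissible difference, then there are $f\in C^\infty(\overline\Omega)$ and $u^1\in C^\infty(\overline\Omega)$ such that both $u^1$ and $u^2:=u^1+w$ solve \eqref{eq:SC}.
\end{prop}

\begin{proof}
We construct the boundary data of the two solutions and then define $f$. Where $\F>0$, we encode a traction $\tau^j+p^j\nu$ by the vector $Y^j:=(p^j,-\tau^j/\F)$. Coulomb's law says that $Y^j$ lies in the cone $\mathcal{C}:=\{(p,\xi)|\ |\xi|\leq p\}$, and that $Y^j$ is a non-negative multiple of $(|u^j_T|,u^j_T)$ if $u^j_T\neq0$. For fixed $u^j_T$ this is a convex condition on $Y^j$.

\emph{Step 1: The annulus.} On $\cA$ we use the frame $(e,n)$ and write $-\tau/\F=(S_1,S_2)$. We need $Y^2-Y^1=(q,S_1,S_2)$ and $u^2_T-u^1_T=|w_T|(1,0)$. Put
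\[
P:=\tfrac12(S_1+q),\qquad Q:=\tfrac12(S_1-q).
\]
Condition \eqref{eq:star} states that $P>0$ where $S_2\geq0$, and that $Q>0$ where $S_2\leq0$. By compactness, $P$ and $Q$ are bounded below by a positive constant on $\{|S_2|\leq2\rho\}$, uniformly for small $\rho>0$.

Let $\phi$ be the convolution of $s\mapsto\max\{s,0\}$ with an even, non-negative mollifier supported in $[-\rho,\rho]$. Then $\phi(s)\geq\max\{s,0\}$, with equality for $|s|\geq\rho$, and $\phi(0)>0$. We define
\[
\alpha:=\frac{\phi(S_2)}{2P},\qquad\beta:=\frac{\phi(S_2)-S_2}{2Q+S_2\alpha},
\]
where $\alpha:=0$ on $\{S_2\leq-\rho\}$ and $\beta:=0$ on $\{S_2\geq\rho\}$. For small $\rho$ these are smooth functions on $\cA$ with
\[
\alpha,\beta\geq0,\qquad\alpha+\beta>0,\qquad\alpha\beta<1,\qquad S_2(1+\alpha\beta)=2(\alpha P-\beta Q).
\]
We set
\begin{align*}
Y^1&:=m_1\,(1+\beta^2,\ \beta^2-1,\ 2\beta),& m_1&:=\frac{Q+P\alpha^2}{1-\alpha^2\beta^2},\\
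Y^2&:=m_2\,(1+\alpha^2,\ 1-\alpha^2,\ 2\alpha),& m_2&:=\frac{P+Q\beta^2}{1-\alpha^2\beta^2},
\end{align*}
and
\[
u^1_T:=\frac{|w_T|\,\alpha\,(\beta^2-1,\ 2\beta)}{(\alpha+\beta)(1-\alpha\beta)},\qquad
u^2_T:=\frac{|w_T|\,\beta\,(1-\alpha^2,\ 2\alpha)}{(\alpha+\beta)(1-\alpha\beta)} .
\]
Then $u^2_T-u^1_T=w_T$. Moreover,
\[
m_2-m_1\beta^2=P,\qquad m_1-m_2\alpha^2=Q,\qquad m_2\alpha-m_1\beta=\frac{\alpha P-\beta Q}{1+\alpha\beta}=\frac{S_2}{2},
\]
which gives $Y^2-Y^1=(q,S_1,S_2)$. On $\{|S_2|\leq2\rho\}$ we have $m_1,m_2>0$. Both $Y^j$ then lie on $\p\mathcal{C}$ and are aligned with $u^j_T$, so both pairs obey Coulomb's law.

On $\{S_2\leq-\rho\}$ we have $u^1_T=0$, $u^2_T=w_T$, $m_1=Q>0$ and $Y^2=m_2(1,1,0)$. The only possible defect is that $m_2$ is negative. We remove it by adding to both $Y^1$ and $Y^2$ the vector $(1,1,0)$, multiplied by a smooth non-negative function of $S_2$ which vanishes for $S_2\geq-\rho$ and is large for $S_2\leq-2\rho$. Symmetrically, on $\{S_2\geq\rho\}$ we have $u^1_T=-w_T$ and $u^2_T=0$, and we add a multiple of $(1,-1,0)$. After this modification Coulomb's law holds on all of $\cA$.

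\emph{Step 2: The rest of the boundary.} If $\rho$ is small, (D3) gives $S_2>\rho$ near $\p B_{1/2}$ and $S_2<-\rho$ near $\p B_3$. The tangential displacements therefore extend smoothly by
\[
(u^1_T,u^2_T):=(-w_T,0)\ \text{ on }B_{1/2},\qquad(u^1_T,u^2_T):=(0,w_T)\ \text{ outside }B_3 .
\]
By (D2), the tractions $(t^1,t^2):=(0,t)$ are compatible with the first pair in a neighborhood of $\overline B_{1/2}$. Likewise, $(t^1,t^2):=(-t,0)$ are compatible with the second pair in a neighborhood of the complement of $B_3$. By convexity we can join these tractions to those from Step 1 with a partition of unity. We obtain smooth tractions with $t^2-t^1=t$, $p^1,p^2\geq0$, $\supp t^1\subset\overline B_{R+1}$ and $\supp t^2\subset\overline B_3$.

Next we choose a smooth function $u^1_\nu\geq0$ on $\p\Omega$ which vanishes on $\overline B_{R+1}$ and near $\Gamma_D$, and which satisfies $u^1_\nu+w_\nu\geq0$ on $\Gamma_C$. This is possible by (D1), since $w$ is smooth near $\overline\Gamma_C$. With $u^2_\nu:=u^1_\nu+w_\nu$ we have $p^1u^1_\nu=0$ and, again by (D1), $p^2u^2_\nu=0$. Hence both sets of boundary data satisfy all boundary conditions in \eqref{eq:SC}.

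\emph{Step 3: The load.} By (A2) the matrix $\xi\mapsto\mathbf{C}(\xi\otimes\nu)\nu$ is invertible. We can therefore choose the normal derivative so as to extend the boundary values of $u^1$ to a field in $C^\infty(\overline\Omega)$ with traction $t^1$. Put $f:=-\dive\sigma(u^1)$. Since $\dive\sigma(w)=0$, both $u^1$ and $u^1+w$ solve \eqref{eq:SC}.
\end{proof}

\subsection{An axisymmetric field in the half-space}

We now construct a field which satisfies (D1) and (D2) in the half-space. It will violate \eqref{eq:star} only in the middle of $\cA$. Fix smooth radial functions $\varphi$ and $b$ on $\R^2$ as follows:
\begin{itemize}
\item $\varphi$ is non-increasing in $r$, with $\varphi=1$ on $\overline B_1$ and $\varphi=0$ outside $B_2$;
\item $b$ is supported in $\{1/4<r<4\}$, with $b=-1$ for $1/2\leq r\leq1$ and $b=1$ for $2\leq r\leq3$.
\end{itemize}

\begin{lem}\label{lem:base}
There are $R\geq5$ and a smooth radial function $h$, which vanishes on $\overline B_R$ and is positive outside, with the following property. For all small $\eps>0$ the fields
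\[
\tau^0:=-\nabla\varphi+\eps b\,e_\theta,\qquad q^0:=\frac{\kappa}{c}\Lambda(\varphi+h),\qquad w^0:=\cN_0(\tau^0+q^0\nu)
\]
satisfy:
\begin{itemize}
\item[(i)] $w^0_\nu=c_0h$, where $c_0:=\kappa/(c^2-\kappa^2)$.
\item[(ii)] $q^0>0$ on $\overline B_1$, $q^0<0$ for $2\leq r<R+1$, and $q^0=0$ for $r\geq R+1$.
\item[(iii)] $w^0_T\neq0$ on $\cA$, and $e^0:=w^0_T/|w^0_T|=e_r+O(\eps)$.
\item[(iv)] There is a smooth phase $\psi:\cA\to\R/2\pi\Z$ such that $\nabla\psi\neq0$, $e^0\cdot\nabla\psi=0$ and $n^0:=\nabla\psi/|\nabla\psi|=e_\theta+O(\eps)$.
\end{itemize}
\end{lem}

\begin{proof}
For $\rho\geq5$ let
\[
h_\rho(x):=\frac{1}{\pi^2}\int_{B_2}\Big(\frac{|x|^2-\rho^2}{\rho^2-|y|^2}\Big)^{1/2}\frac{\varphi(y)}{|x-y|^2}\,dy\quad\text{for }|x|>\rho,
\]
and let $h_\rho:=0$ on $\overline B_\rho$. This is M.~Riesz's solution of the exterior Dirichlet problem for $\Lambda$, see \cite{La72}: the function $\varphi+h_\rho$ equals $\Lambda^{-1}$ of an integrable function which vanishes outside $\overline B_\rho$. For $2\leq|x|<\rho$ the non-negative function $\varphi+h_\rho$ vanishes at $x$. The singular integral formula for $\Lambda$ then gives $\Lambda(\varphi+h_\rho)(x)<0$.

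Let $h$ be the average of $h_\rho$ against a smooth probability density in $\rho$ which is positive exactly on $(R,R+1)$. The averaging smooths out the factor $(|x|^2-\rho^2)_+^{1/2}$, so $h$ is smooth. It vanishes exactly on $\overline B_R$, and the last two claims of (ii) hold.

We have $h\leq CR^{-1}|x|^{-1}$. Hence $\Lambda h$ and $\nabla\Lambda^{-1}h$ are $O(R^{-2})$ on $\overline B_3$. Since $\varphi$ attains its maximum at every point of $\overline B_1$, we have $\Lambda\varphi>0$ there. This yields the first claim of (ii) for large $R$.

As $be_\theta$ is divergence free, one checks by insertion into \eqref{eq:flat} that
\[
w^0_\nu=c_0h,\qquad w^0_T=c^{-1}\nabla\Lambda^{-1}(\kappa c_0h-\varphi)+\eps\mu^{-1}\Lambda^{-1}(be_\theta).
\]
The kernel of $\Lambda^{-1}$ is strictly decreasing, and $\varphi$ is non-increasing and non-constant. A reflection in a line through the origin thus shows that $\p_r\Lambda^{-1}\varphi<0$ for $r>0$. This gives (iii), if we fix $R$ large and then take $\eps$ small.

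Finally, $e^0\cdot e_r$ and $e^0\cdot e_\theta$ depend only on $r$. Thus (iv) holds for $\psi=\theta+\psi_0(r)$ with $\psi_0'=-(e^0\cdot e_\theta)/(r\,e^0\cdot e_r)$.
\end{proof}

\subsection{Transversal oscillations}

The next result provides the profiles of an oscillation which enforces \eqref{eq:star}. It is here that the size of $F$ turns out to be irrelevant.

\begin{prop}\label{prop:osc}
For every sufficiently small $\eps>0$ there are real trigonometric polynomials $g(x,s)$, $k(x,s)$ in $s$ with zero mean, whose coefficients are smooth on $\cA$ and vanish near $\p\cA$, such that for all $x\in\cA$ and $s\in\R$
\begin{equation}\label{eq:profile}
\tau^0\cdot e^0+\mu|\p_s|k+F\,\Theta\big(\tau^0\cdot n^0+c|\p_s|g,\ q^0+\kappa\,\p_sg\big)<0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\cA':=\{1\leq r\leq2\}$. By Lemma \ref{lem:base} we have $\tau^0\cdot n^0=O(\eps)$ on $\cA$. On $\cA\setminus\cA'$ we have $\tau^0=\eps be_\theta$. Therefore, with a constant $c_1>0$ independent of $\eps$,
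\begin{equation}\label{eq:collar}
\tau^0\cdot e^0=O(\eps^2),\qquad|\tau^0\cdot n^0|\geq\frac{\eps}{2},\qquad\sgn(\tau^0\cdot n^0)\,q^0\leq-c_1\qquad\text{on }\cA\setminus\cA' .
\end{equation}

\emph{Step 1: Choice of $g$.} We have $\langle\sgn(\sin s)\sin3s\rangle=\frac{2}{3\pi}>\frac16$. We can thus fix $\eps_0\in(0,1)$ such that
\begin{equation}\label{eq:sixth}
\langle\sgn(\sin s+a_0+a_1\cos3s)\sin3s\rangle\geq\tfrac16\qquad\text{whenever }|a_0|,|a_1|\leq3\eps_0 .
\end{equation}
Let $\zeta_1,\zeta_2$ be cut-off functions with values in $[0,1]$ and compact support in the interior of $\cA$, such that $\zeta_2=1$ on $\cA'$ and $\zeta_1=1$ on $\supp\zeta_2$. For a large constant $A$ we put
\[
g:=A(\zeta_1\sin s-\eps_0\zeta_2\cos3s).
\]
We abbreviate
\[
\alpha:=\tau^0\cdot n^0+c|\p_s|g,\qquad\Xi:=\tau^0\cdot e^0+F\,\Theta(\alpha,q^0+\kappa\p_sg).
\]
For each $x$ the trigonometric polynomial $\alpha(x,\cdot)$ is not identically zero, so it has only finitely many zeros on the circle.

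\emph{Step 2: The mean of $\Xi$ is negative.} We have $\langle\sgn(\alpha)\,\p_s|\p_s|g\rangle=c^{-1}\langle\p_s|\alpha|\rangle=0$ and $\p_s(g-|\p_s|g)=-6A\eps_0\zeta_2\sin3s$. For small $\eps$, \eqref{eq:sixth} therefore gives $\langle\sgn(\alpha)\p_sg\rangle\leq-A\eps_0\zeta_2$. Hence
\begin{equation}\label{eq:mean}
\langle\Xi\rangle\leq\tau^0\cdot e^0+Fq^0\langle\sgn\alpha\rangle-F\kappa A\eps_0\zeta_2 .
\end{equation}
We fix $A\geq1$, independently of $\eps\leq1$, so large that the right hand side is negative on $\cA'$.

Now let $x\in\cA\setminus\cA'$. The function $c|\p_s|g$ changes sign under $s\mapsto s+\pi$. Thus $\langle\sgn\alpha\rangle$ has the sign of $\tau^0\cdot n^0$, and its modulus is the fraction of the circle on which $\big|c|\p_s|g\big|<|\tau^0\cdot n^0|$. As $c|\p_s|g$ has a zero and Lipschitz constant at most $CA$, this fraction is at least $\eps/(CA)$. By \eqref{eq:collar} and \eqref{eq:mean},
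\[
\langle\Xi\rangle\leq C\eps^2-\frac{c_1F\eps}{CA}<0
\]
if $\eps$ is small.

\emph{Step 3: Choice of $k$.} The function $\Xi$ is bounded and upper semicontinuous in $(x,s)$. For fixed $x$ it is a decreasing limit of continuous functions of $s$. By Step 2 there is therefore a trigonometric polynomial $K_x$ with zero mean such that $\Xi(x,\cdot)+K_x<0$. By upper semicontinuity this inequality persists in a neighborhood of $x$. Near $\p\cA$ we have $g=0$, and \eqref{eq:collar} gives $\Xi<0$, so that we can take $K_x=0$ there.

A finite partition of unity on $\cA$ now yields a trigonometric polynomial $K(x,s)$ with zero mean, which vanishes near $\p\cA$ and satisfies $\Xi+K<0$. We set $k:=\mu^{-1}|\p_s|^{-1}K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3d}}

By Proposition \ref{prop:split} it suffices to find an admissible difference. Such a field is non-zero by (D3).

We fix $\eps$ so small that Proposition \ref{prop:osc} applies and that, by Lemma \ref{lem:base} (ii),
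\begin{equation}\label{eq:strict}
|\tau^0|<Fq^0\ \text{ on }\overline B_{1/2},\qquad|\tau^0|<-Fq^0\ \text{ for }3\leq r<R+1 .
\end{equation}
We also have $\tau^0\cdot n^0<0$ on $\p B_{1/2}$ and $\tau^0\cdot n^0>0$ on $\p B_3$.

\emph{Step 1: Adding the oscillation.} For a large integer $N$ we define the tangential field
\[
w^N(x):=\frac{1}{N|\nabla\psi|}\Big(g(x,N\psi)\,n^0+k(x,N\psi)\,e^0\Big).
\]
It is smooth, supported in a fixed compact subset of the interior of $\cA$, and of size $O(1/N)$. It is a finite sum of oscillations whose frequencies are non-zero multiples of $N\nabla\psi$, and $\nabla\psi$ is parallel to $n^0$. The leading term in the expansion of the Fourier multiplier \eqref{eq:flat} on such oscillations is given by its symbol. Hence, uniformly,
\begin{equation}\label{eq:wkb}
L_0w^N=\Big(c|\p_s|g\;n^0+\mu|\p_s|k\;e^0+\kappa\,\p_sg\;\nu\Big)\Big|_{s=N\psi}+O(1/N).
\end{equation}

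Let $\chi_0$ be a cut-off function with compact support in the interior of $\cA$ which equals one near the supports of $g$ and $k$. We set
\[
t^*:=\tau^0+q^0\nu+\chi_0L_0w^N .
\]
Off the diagonal, the kernel of $L_0$ is smooth and homogeneous of degree $-3$. By non-stationary phase, $(1-\chi_0)L_0w^N$ and all its derivatives are $O(N^{-j}(1+|x|)^{-3})$ for every $j$. It follows that
\begin{equation}\label{eq:tail}
\cN_0t^*=w^0+w^N+O(1/N)\qquad\text{in }C^3(\overline B_{R+2}).
\end{equation}
In particular, $(\cN_0t^*)_\nu=c_0h+O(1/N)$ in this norm.

\emph{Step 2: Correcting the normal displacement.} Condition (D1) is not open, so we have to enforce it exactly in the body. Let $\chi\in C_c^\infty(B_{R+2/3})$ equal one on $B_{R+1/2}$. Let $\chi'$ be a smooth function which vanishes on $B_{R+1/3}$ and equals one outside $B_{R+1/2}$. Denoting the normal-normal entry by the index $\nu\nu$, we consider
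\[
T^\delta:=\chi\,\cN^\delta_{\nu\nu}\,\chi+\chi'(1-\Delta)^{-1/2}\chi'\qquad\text{on }\R^2 .
\]
Let $T^0$ be defined in the same way with $\cN_0$. These are elliptic operators of order $-1$. Since $(\cN_0)_{\nu\nu}$ is a positive multiple of $\Lambda^{-1}$ and $\chi^2+\chi'^2\geq1$, the operator $T^0$ is coercive on $H^{-1/2}$. By elliptic regularity it is an isomorphism from $H^2$ to $H^3$. By Lemma \ref{lem:scale} the same holds for $T^\delta$ if $\delta$ is small, with a uniform bound for the inverse. We put
\[
\tilde q:=\chi\,(T^\delta)^{-1}\Big[\chi\big(c_0h-(\cN^\delta t^*)_\nu\big)\Big],\qquad t:=t^*+\tilde q\,\nu,\qquad w:=\cN^\delta t .
\]
By ellipticity, $\tilde q\in C_c^\infty(B_{R+2/3})$. On $B_{R+1/3}$ we have $\chi=1$ and $\chi'=0$, and therefore
\begin{equation}\label{eq:exact}
w_\nu=c_0h\quad\text{on }B_{R+1/3}.
\end{equation}
Moreover, \eqref{eq:tail} and Lemma \ref{lem:scale} give
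\begin{equation}\label{eq:small}
\limsup_{\delta\to0}\Big(\|\tilde q\|_{H^2}+\|w-w^0\|_{C^0(\overline B_{R+2})}\Big)\leq C/N,
\end{equation}
where $C$ does not depend on $N$. The norm $\|\tilde q\|_{H^2}$ controls $\|\tilde q\|_{C^0}$.

\emph{Step 3: Verification of (D1)--(D3).} We choose first $N$ large and then $\delta$ small. In the rescaled coordinates, $\F\to F$ uniformly on $\overline B_{R+2}$ as $\delta\to0$. The traction $t$ is supported in $\overline B_{R+1}$.

Condition (D1) follows from \eqref{eq:exact} for $r<R+1/3$. For $R+1/3\leq r\leq R+2$ it follows from \eqref{eq:small}, since $h>0$ there.

Outside the interior of $\cA$ we have $t=\tau^0+(q^0+\tilde q)\nu$. Thus (D2) follows from \eqref{eq:strict} and \eqref{eq:small} for $r\leq R+2/3$. For $r>R+2/3$ it holds because there $t=q^0\nu$ and $q^0\leq0$.

By \eqref{eq:small}, $w_T$ does not vanish on $\cA$, and $e=w_T/|w_T|$ is uniformly close to $e^0$. Let $n\perp e$ be the unit field close to $n^0$. The signs of $\tau\cdot n$ on $\p\cA$ are then as required. Consider the set of all tuples
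\[
\big(e^0,\ n^0,\ \tau^0+c|\p_s|g\,n^0+\mu|\p_s|k\,e^0,\ q^0+\kappa\p_sg,\ F\big),\qquad(x,s)\in\cA\times\R .
\]
This set is compact and independent of $N$ and $\delta$. By \eqref{eq:profile} it lies in the open set defined by \eqref{eq:star}. By \eqref{eq:wkb} and \eqref{eq:small}, the values of $(e,n,\tau,q,\F)$ on $\cA$ are arbitrarily close to it. This proves (D3).

Undoing the scaling multiplies $w$ by the positive constant $\delta$, which does not affect (D1)--(D3). We have thus found an admissible difference. \qed

\section{Appendix}\label{sec:app}

It remains to prove the regularity statement used in Section \ref{sec:2d} and the scaling statement used in Section \ref{sec:3d}.

\subsection{Proof of Lemma \ref{lem:reg}}

\emph{Step 1: Localization.} Let $\zeta\in C_c^\infty(\Gamma_C)$ with $0\leq\zeta\leq1$, and let $v\in H^{1/2}(\Gamma;\R^2)$ with $v_2\geq0$. Testing \eqref{eq:weak} with $u+\zeta v_2\nu$ shows that $p\geq0$ on $\Gamma_C$. Put $y:=\zeta u$ and $\hat t:=\zeta t$, so that $y_2\geq0$ and $\hat t_2\geq0$ on $\Gamma$. Testing with $(1\pm\zeta^2)u$ and with $u+\zeta v$ gives
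\begin{equation}\label{eq:loc}
\langle\hat t,y\rangle+\langle\F\hat t_2,|y_1|\rangle=0,\qquad\langle\hat t,v\rangle+\langle\F\hat t_2,|v_1|\rangle\geq0 .
\end{equation}
By \eqref{eq:b} we have $\hat t=Ly+\hat b$ on $\Gamma$, where $\hat b=\zeta b+[\zeta,L]u\in L^2(\Gamma)$.

\emph{Step 2: A regularized half derivative.} For $0<h\leq1$ let $R_h:=(1+h\Lambda)^{-1}$, and let $T_h$ be the Fourier multiplier with symbol
\[
T_h(k):=\Big(1+\frac{|k|}{1+h|k|}\Big)^{1/2},\qquad\text{so that }T_h^2=1+h^{-1}(1-R_h).
\]
We insert $v=R_hy$ into \eqref{eq:loc} and use $|R_hy_1|\leq R_h|y_1|$. This yields
\begin{equation}\label{eq:Th}
\langle T_h\hat t,T_hy\rangle\leq-F\langle T_h(\eta\hat t_2),T_h|y_1|\rangle .
\end{equation}

For $|k|\geq1$ we have $|\p_k^jT_h|\leq C_j|k|^{-j}T_h$ and $1\leq T_h\leq C|k|^{1/2}$, uniformly in $h$. By the symbolic calculus, $T_hLT_h^{-1}-L$ and $T_h\eta T_h^{-1}$ are therefore of order zero, uniformly in $h$. Together with G\aa rding's inequality this gives
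\begin{align*}
\langle T_h\hat t,T_hy\rangle&\geq C^{-1}\|T_hy\|_{1/2}^2-C\big(\|y\|_{1/2}^2+\|\hat b\|_0^2\big),\\
\|T_h(\eta\hat t_2)\|_{-1/2}&\leq C\big(\|T_hy\|_{1/2}+\|\hat b\|_0\big).
\end{align*}
Next, $(1+|k|)T_h(k)^2$ is comparable to $1+k^2/(1+h|k|)$. Hence, with constants independent of $h$,
\[
\|T_hv\|_{1/2}^2\sim\|v\|_0^2+\frac1h\int_{-h}^h\frac{\|v(\cdot+s)-v\|_0^2}{s^2}\,ds .
\]
The right hand side does not increase if $v$ is replaced by $|v|$. Thus $\|T_h|y_1|\|_{1/2}\leq C\|T_hy\|_{1/2}$.

None of these constants depends on $\zeta$ or $u$. If $F$ is small, we can therefore absorb the right hand side of \eqref{eq:Th} and obtain
\[
\|T_hy\|_{1/2}\leq C\big(\|y\|_{1/2}+\|\hat b\|_0\big).
\]
Letting $h\to0$ shows that $y\in H^1(\Gamma)$, and hence $\hat t\in L^2(\Gamma)$.

\emph{Step 3: The pointwise laws.} The inequality in \eqref{eq:loc} now gives $|\hat t_1|\leq\F\hat t_2$ almost everywhere. The equality in \eqref{eq:loc} then states that the two non-negative functions $\hat t_2y_2$ and $\hat t_1y_1+\F\hat t_2|y_1|$ have vanishing total integral. Both are therefore zero almost everywhere. As $\zeta$ was arbitrary, the lemma follows. \qed

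\subsection{Proof of Lemma \ref{lem:scale}}

In local coordinates, $\cN$ is the sum of an operator with a smooth kernel $\mathsf{k}(x,y)$ and an operator with a classical symbol $\mathsf{n}(x,\xi)$ of order $-1$. The principal part $\mathsf{n}_{-1}(0,\xi)$ is the symbol of $\cN_0$.

After rescaling, the smooth kernel becomes $\delta\,\mathsf{k}(\delta x,\delta y)$, which tends to zero locally in $C^\infty$. The symbol becomes $\delta^{-1}\mathsf{n}(\delta x,\xi/\delta)$. On $\{|\xi|\geq1\}$ it converges to $\mathsf{n}_{-1}(0,\xi)$ in all seminorms of $S^{-1}$, locally uniformly in $x$. On $\{|\xi|\leq2\}$ it is bounded by $C/|\xi|$, together with all its $x$-derivatives, and it converges pointwise. Since $1/|\xi|$ is locally integrable in $\R^2$, the low frequency parts have kernels which converge locally in $C^\infty$. The claim follows from the continuity of pseudodifferential operators on Sobolev spaces. \qed

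\end{document}
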